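\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}

\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\fa}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dv}{\operatorname{div}}
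\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\allowdisplaybreaks

\title{Motion by mean curvature from Glauber-Kawasaki dynamics:\\ the optimal range of scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider the Glauber-Kawasaki dynamics on a torus of size $N$ in dimension
$d\ge2$, with exchanges speeded up by $N^2$ and balanced bistable flips speeded up
by $K\to\infty$. In a frame moving with an explicit velocity of order $K/N$, we prove
that the interfaces move by mean curvature whenever $K\ll N^{4/3}$ for $d\ge3$ and
$K\ll N^{4/3}(\log N)^{-2/3}$ for $d=2$. This range is optimal. At the threshold the
limit is a mean curvature flow with an explicit forcing term. Beyond it, up to
$K=N^{2-\kappa}$, the forcing alone drives the interface on a shorter time scale.
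The results hold past singularities, for arbitrary local flip rates, and under a
condition only on the local averages of the initial configuration.
\end{abstract}

\section{Introduction}

This paper determines how fast the Glauber part of the Glauber-Kawasaki dynamics can
be run if the interfaces are still to move by mean curvature. When the exchanges have
speed $N^2$ and the flips have speed $K$, an interface is about $N/\sqrt K$ sites
thick. The larger $K$ is, the fewer sites take part in the local averaging, and the
further the system is from its reaction-diffusion approximation.

We compute the first correction to this approximation and follow its effect over
macroscopic times. In general the correction destroys the balance between the two
phases, and it competes with the curvature when $K$ is of order $N^{4/3}$, up to a
logarithm for $d=2$.

\subsection{Known results on the interface limit}

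Let $\T_N^d=(\Z/N\Z)^d$, $d\ge2$. The process $\eta^N(t)$ on $\{0,1\}^{\T_N^d}$ has
generator $N^2L_K+KL_G$, where
$$
L_KF(\eta)=\frac12\sum_{|x-y|=1}\{F(\eta^{x,y})-F(\eta)\},\qquad
L_GF(\eta)=\sum_x c(\tau_x\eta)\{F(\eta^x)-F(\eta)\}.
$$
Here $\eta^{x,y}$ and $\eta^x$ result from an exchange and a flip, $\tau_x$ is the
shift, and $c=c^+(1-\eta_0)+c^-\eta_0\ge0$ is a local function, with $c^\pm$ independent
of $\eta_0$. Put $\eta_A=\prod_{x\in A}\eta_x$ and
$$
g=(1-2\eta_0)c=\sum_A\hat g(A)\eta_A .
$$
For a local function $F$, let $\bar F(u)$ be its expectation under the product measure
$\nu_u$ with means $u=(u_x)$. This is a multilinear polynomial, and $\partial_x$ denotes
the derivative in $u_x$. We write $\bar F(\rho)$ when $u\equiv\rho$, and set
$f(\rho)=\bar g(\rho)$.

For fixed $K$, the empirical measure $\a^N(t)=N^{-d}\sum_x\eta_x^N(t)\de_{x/N}$ converges
to the solution of $\partial_t\rho=\De\rho+Kf(\rho)$ on $\T^d$ \cite{DFL}. Suppose that
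$f$ is bistable and balanced, and let $K\to\infty$ with $N$. Funaki and Tsunoda
\cite{FT} proved that $\a^N(t)$ converges to a two-valued profile whose interface moves
by mean curvature. They assumed $K\le\mathrm{const}\cdot(\log N)^{1/2}$, attractive
three-site rates, a smooth flow, and well-prepared initial data of small relative
entropy. Earlier, Bonaventura \cite{Bo} and Katsoulakis and Souganidis \cite{KS} had
obtained this limit for correlation functions. The result of \cite{KS} holds for all
times, under the condition $\sqrt K=o((N/\sqrt K)^{\zeta^*})$ for some $\zeta^*>0$.

\subsection{The scales and the main result}

Set
$$
R=\sqrt K,\qquad \ell=\frac N{\sqrt K},\qquad
\de=\begin{cases}\ell^{-2}\log\ell,&d=2,\\ \ell^{-2},&d\ge3,\end{cases}
\qquad \theta_N=R\de .
$$
We assume three conditions. In the second, $w_0$ is a given continuous function on $\T^d$.

\begin{itemize}
\item[(B1)] $f$ has exactly three zeros $0<\a_1<\a_*<\a_2<1$ in $[0,1]$, with
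$f'(\a_1)<0$, $f'(\a_2)<0$ and $\int_{\a_1}^{\a_2}f=0$.
\item[(B2)] For each compact $Q\subset\{w_0<0\}$ there is $\rho<\a_*$ such that, for
every $r>0$, with probability tending to $1$ the average of $\eta^N(0)$ is at most $\rho$
on every cube of side $\lceil r\ell\rceil$ centered in $NQ$. The same holds on
$\{w_0>0\}$ with the inequalities reversed.
\item[(B3)] $K\to\infty$, $K\le N^{2-\kappa}$ for some $\kappa>0$, and
$\theta_N\to\theta\in[0,\infty]$.
\end{itemize}

To describe the limit, let $W(\rho)=-\int_{\a_1}^\rho f$, $P_0=\sqrt{2W}$ and
$\sigma=\int_{\a_1}^{\a_2}P_0$. For $n\in\R^d$ define
\begin{gather*}
b(\rho)=\sum_xx\,\partial_x\bar g(\rho),\qquad
\bar b=\frac1\sigma\int_{\a_1}^{\a_2}bP_0,\qquad \b=b-\bar b,\\
P_1(\rho,n)=-\frac1{P_0(\rho)}\int_{\a_1}^\rho(\b\cdot n)P_0 .
\end{gather*}
Note that $P_1=O(P_0)$, by the choice of $\bar b$. For a finite set $A\subset\Z^d$ and
$p\in\R^d$, put
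$$
S_{\rho,p}(A)=\sum_{x\in A}\Cov_{\nu_\rho}(\tau_xg,\eta_{A\setminus\{x\}})
-\rho^{|A|-2}\sum_{i=1}^dp_i^2\,\#\{x:\{x,x+e_i\}\subset A\},
$$
where the last term is absent for $|A|\le1$. Let $A_s$ be the rate-one stirring process
on $\Z^d$ started from $A$, and set
\begin{equation}\label{eq:C}
\cC(\rho,p)=\begin{cases}
\dfrac{f''(\rho)}{4\pi}\Big\{\rho(1-\rho)(f'+\bar c^++\bar c^-)(\rho)-|p|^2\Big\},&d=2,\\[3mm]
\displaystyle\sum_A\hat g(A)\int_0^\infty\E\,S_{\rho,p}(A_s)\,ds,&d\ge3.
\end{cases}
\end{equation}
The forcing term is the following even polynomial in $n$:
\begin{multline}\label{eq:V}
\cV(n)=\frac1\sigma\int_{\a_1}^{\a_2}\Big[\cC(\rho,P_0n)
+1_{d\ge3}\Big\{(\b\cdot n)P_1-\frac f2\sum_x(x\cdot n)^2\partial_x\bar g\\
+W\sum_{x,y}(x\cdot n)(y\cdot n)\partial_x\partial_y\bar g\Big\}\Big]d\rho .
\end{multline}
For $d=2$ it is a constant, since $\int_{\a_1}^{\a_2}f''W=0$.

If $\theta<\infty$, let $(a_1,a_2)=(1,\theta)$ and $t_N=t$. If $\theta=\infty$, let
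$(a_1,a_2)=(0,1)$ and $t_N=t/\theta_N$. Let $w$ be the unique viscosity solution
\cite{Gi} of
\begin{equation}\label{eq:LS}
\partial_tw=|\nabla w|\Big\{a_1\dv\frac{\nabla w}{|\nabla w|}
+a_2\cV\Big(\frac{\nabla w}{|\nabla w|}\Big)\Big\},\qquad w(0,\cdot)=w_0 .
\end{equation}
Let $\chi_t=\a_1$ on $\{w(t,\cdot)\le0\}$ and $\chi_t=\a_2$ elsewhere. The empirical
measure in the moving frame is
$$
\tilde\a^N(t)=N^{-d}\sum_x\eta_x^N(t)\,\de_{x/N+t\bar bK/N}.
$$

\begin{theorem}\label{thm:main}
Assume {\rm(B1)--(B3)}. Let $t>0$, and let $\fa\in C(\T^d)$ vanish almost everywhere on
$\{w(t,\cdot)=0\}$. Then, for every $\e>0$,
$$
\lim_{N\to\infty}\P\big(|\lan\tilde\a^N(t_N),\fa\ran-\lan\chi_t,\fa\ran|>\e\big)=0 .
$$
\end{theorem}

We say that \emph{the mean curvature limit holds} for $\tilde\a^N$, or for $\a^N$, if
the following is true. For every smooth separating hypersurface $\Ga_0$, with signed
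distance $w_0$, and all initial laws satisfying (B2), the measure at time $t>0$ converges in
probability to the profile given by the mean curvature flow of $\Ga_0$, as long as this flow is smooth.

\begin{cor}\label{cor:sharp}
Assume {\rm(B1)}, $K\to\infty$ and $K\le N^{2-\kappa}$.

{\rm(1)} The mean curvature limit holds for $\tilde\a^N$ if
\begin{equation}\label{eq:range}
K=o(N^{4/3})\quad(d\ge3),\qquad K=o\big(N^{4/3}(\log N)^{-2/3}\big)\quad(d=2).
\end{equation}
If $\cV\not\equiv0$ on the unit sphere, then \eqref{eq:range} is also necessary.

{\rm(2)} Under \eqref{eq:range}, it holds for $\a^N$ if and only if $\bar bK/N\to0$.
\end{cor}

\begin{exa}\label{exa}
The rates $c^+=32\eta_{n_1}\eta_{n_2}+3$ and $c^-=19-16\eta_{n_1}$ are the example of
\cite{FT}. Here $\bar b=(78n_1+38n_2)/5$. For $d=2$ we have $\cV=-102/(5\pi)$. For $d\ge3$,
$n_1=je_1$ and $n_2=e_2$, we have $\cV(e_1)=-\frac{28}{25}j^2+O(1)$ as $j\to\infty$.
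So in every dimension both thresholds, $K\asymp N$ in the fixed frame and
\eqref{eq:range} in the moving frame, are attained within the class of \cite{FT}.
\end{exa}

The proof has a probabilistic part and an analytic part. In Sections \ref{sec:2} and
\ref{sec:3} we study the prediction of the density from the configuration a time of order
$1/K$ earlier. It solves an Allen-Cahn equation with an explicit correction of size $\de$
and a small martingale noise. Only estimates over times of order $1/K$ enter, so that no
factor $e^{CK}$ arises. In Section \ref{sec:4} we control this equation over macroscopic
times by a convex Lyapunov functional.

By the entropy inequality, (B2) holds if the initial law has relative entropy $o(\ell^d)$
with respect to a product measure whose means converge, locally uniformly on
$\{w_0\ne0\}$, to a continuous profile lying on the appropriate side of $\a_*$.
The hypotheses of \cite{FT} are a special case. Deterministic initial configurations are
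also allowed, and attractiveness is not used.

In the notation of \cite{KS}, Corollary \ref{cor:sharp} gives $\zeta^*=2$, with a
logarithmic correction for $d=2$, and shows that no larger exponent works for general rates.
The entropy method of \cite{JM,FT} has been extended to other conservative dynamics in
\cite{EFHPS,FMST,Fu}, with $K$ at most logarithmic in $N$. The interest of reaching powers
of $N$ is pointed out in \cite{FLS}. Huang and Durrett \cite{HD} use duality, also at a
logarithmic scale, and Hughes and Lin \cite{HL} continue their results past singularities.

Several of our tools have known sources. The dual process goes back to \cite{DFL,DN}.
The identity behind Lemma \ref{lem:mf} is the computation of \cite{JM} and
\cite[Corollary 2.6]{FT} in another form, and \eqref{eq:cov} is a Clark-Ocone type formula.
Corrections of order $\ell^{-2}$ and $\ell^{-2}\log\ell$ are known for the critical value
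of the contact process with stirring \cite{BM,LV}. The Lyapunov functional combines a
Cole-Hopf weight with a completion of the square similar to that of \cite{FiLS}.
The passage from smooth barriers to viscosity solutions follows \cite{BS}.

One case remains open. Suppose that $\cV\equiv0$, as for rates invariant under
$\eta\mapsto1-\eta$. We then obtain mean curvature flow for every $\theta<\infty$. For
$\theta=\infty$ we only show that the interface stays at rest in the moving frame on the
time scale $1/\theta_N$, and we do not identify its later motion.

\section{The effective equation}\label{sec:2}

We first formulate Theorem \ref{thm:eff}, which is the outcome of the probabilistic part,
and then prepare the tools for its proof. From now on time is measured in units of $1/K$.
Thus the process, denoted by $\eta_t$, has generator $\ell^2L_K+L_G$. Its natural filtration is
$\cF_t$. By (B3), $R\le N\le\ell^C$.

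\subsection{The predicted density}

Fix an integer $m\ge2$, and let $h=1/\lceil\ell^{5/4}\rceil$. We call $h\Z$ the grid. Let
$[t]$ be the last grid time not after $t$, and $\cG_t=\cF_{[t]-m}$. Take a Schwartz
function $\Theta$ whose Fourier transform has compact support and equals $1$ near $0$.
For $u:\T_N^d\to\R$, extended periodically, set
$$
Iu(y)=\sum_{x\in\Z^d}\ell^{-9d/10}\,\Theta\big(\ell^{1/10}(y-x/\ell)\big)u(x),
\qquad y\in R\T^d .
$$
The predicted density is
$$
v(t,y)=I\big(\E[\eta_t|\cG_t]\big)(y-t\bar b/\ell),\qquad t\ge m .
$$
Define
\begin{multline*}
\cR[v]=\cC(v,\nabla v)+1_{d\ge3}\Big\{\frac1{12}\sum_i\partial_{y_i}^4v
+\frac12\sum_x\partial_x\bar g(v)(x\cdot\nabla)^2v\\
+\frac12\sum_{x,x'}\partial_x\partial_{x'}\bar g(v)(x\cdot\nabla v)(x'\cdot\nabla v)\Big\}.
\end{multline*}

\begin{theorem}\label{thm:eff}
The following hold uniformly in the initial law.

{\rm(1)} The spatial derivatives of $v$ up to order $5$ are bounded, and
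$v(t,(x+t\bar b)/\ell)=\E[\eta_t(x)|\cG_t]+o(1)$. Between grid times,
\begin{equation}\label{eq:eff}
\partial_tv=\De v+f(v)+\ell^{-1}\b(v)\cdot\nabla v+\de\cR[v]+o(\de).
\end{equation}
These bounds are deterministic and uniform in $(t,y)$.

{\rm(2)} At a grid time $t>m$, the jump $\xi=v(t)-v(t-)$ satisfies $\E[\xi|\cG_{t-}]=0$,
$$
\E[\xi(y)^2|\cG_{t-}]\le\frac{C_mh\de}{\log\ell},\qquad
\P(\|\xi\|_\infty>\ell^{-3/2}|\cG_{t-})=O(\ell^{-p})\quad\text{for every }p .
$$

{\rm(3)} For each $\ga>0$ there is $m$ such that the following holds for all small
$\e_1>0$ and large $N$. Let $H_t$ be the event that
$\E[\eta_r(x)|\cG_{t-}]\in[\a_1-\e_1,\a_2+\e_1]$ for all $x$ and $r\in[t-h-m+1,t]$.
On $H_t$, if $v(t-,y)$ is within $2\e_1$ of $\a_1$ or $\a_2$, then
$$
\E[\xi(y)^2|\cG_{t-}]\le\ga h\de/\log\ell .
$$

{\rm(4)} For fixed $T$, with probability tending to $1$,
$\E[\eta_t(x)|\cF_s]-\E[\eta_t(x)|\cF_{s'}]=o(1)$ uniformly in $x$, in $t\le TK$, and in
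grid times $s,s'\in[t-m-1,t-1]$.
\end{theorem}

By the Markov property it suffices to study the process started from an arbitrary
deterministic configuration $\eta$, for times at most $m+2$. We do so in the rest of this
section and in Section \ref{sec:3}. Constants may depend on $m$, but not on $\eta$. Write
$\lan F\ran_t=\E F(\eta_t)$ and $u_t(x)=\lan\eta_x\ran_t$.

\subsection{The dual process}

Let $\De^\ell$ and $\nabla^\ell$ be the discrete Laplacian and gradient for the mesh
$1/\ell$, and let $p_r$ be the kernel of $e^{r\De^\ell}$. Put
$$
\ell_r=(1+\ell^2r)^{1/2},\qquad G_r(x)=\ell_r^{-d}e^{-|x|/\ell_r}.
$$
We use the standard bounds $p_r\le CG_r$ and $|\nabla^\ell p_r|\le C(\ell/\ell_r)G_r$.

Let $\bar u$ solve $\partial_t\bar u(x)=\De^\ell\bar u(x)+\bar g(\tau_x\bar u)$ with
$\bar u_0=\eta$. It takes values in $[0,1]$. By Duhamel's formula,
\begin{equation}\label{eq:grad}
|\nabla^\ell\bar u_t|+|\nabla^\ell u_t|\le C\ell/\ell_t .
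\end{equation}
Iterating the same argument, the difference quotients of $\bar u_t$ of each order are bounded
when $t$ is bounded away from $0$. Multiplying the equation by $\bar u$ times the weight below
and summing by parts gives, for fixed $c>0$,
\begin{equation}\label{eq:energy}
\int_0^{m+2}\sum_xe^{-c|x-x_0|/\ell}\,|\nabla^\ell\bar u_s(x)|^2ds\le C\ell^d .
\end{equation}

Let $\La$ be a finite symmetric set containing $0$, the unit vectors, and the sites on which
$c$ depends. Two distinct sites are \emph{close} if their difference is in $\La$.
Construct the process from Poisson exchanges of rate $\ell^2$ on the bonds and Poisson marks
of rate $c_*=\max c$ on the sites. A mark at $x$ carries a uniform label $U\in[0,1]$, and it flips
$\eta_x$ if $c(\tau_x\eta)>c_*U$. Each such event $e$ is a map on configurations.
The symbol $\sum_e$ denotes summation over events weighted by their intensities, so that
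the generator is $F\mapsto\sum_e(F\circ e-F)$.

Fix $t$ and a function $F$ of the sites in $A$. Let $F_r$ be the composition of $F$ with the
events in $(t-r,t]$, so that $F(\eta_t)=F_r(\eta_{t-r})$. As $r$ increases, $F_r$ jumps
to $F_r\circ e$. It depends only on the sites of a set $\cA_r$, which starts from $A$, is
moved by the exchanges, and acquires $x+\La$ when it meets a mark at $x$.

The marks met by different points of $\cA_r$ are independent of each other and of the
exchanges. We may therefore build $\cA_r$ from a forest of independent branching processes,
one for each point of $A$, independent of the exchanges. Each individual gives birth at
rate $c_*$ to children at the relative positions $\La\setminus\{0\}$. A child born on an
occupied site is discarded with its descendants. Given the forest, the \emph{line} of
ancestors of an individual follows the exchanges and makes prescribed jumps in $\La$ at
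prescribed times. The lines of two retained individuals occupy different sites once they
have separated in the forest.

\begin{lem}\label{lem:lines}
Given the forest, the probability that two lines started from distinct sites $x_1,x_2$ stay
apart, and are at given close sites $x,y$ at time $r$, is at most $YG_r(x-x_1)G_r(x-x_2)$.
Here $Y$ depends only on the trees of the two lines and has all moments. Moreover,
\begin{equation}\label{eq:pairs}
\E\,\#\{\text{close pairs in }\cA_r\}\le C|A|^2\ell_r^{-15/8}.
\end{equation}
\end{lem}

\begin{proof}
For stirring particles $X^i$ started from distinct sites $x_i$ and for $\psi\ge0$,
Liggett's inequality \cite[Proposition VIII.1.7]{Li} states that
\begin{equation}\label{eq:lig}
\E\prod_i\psi(X_r^i)\le\prod_i(p_r*\psi)(x_i).
\end{equation}
At a jump of one line by $x'\in\La$, we use
$\psi(\cdot+x')\otimes\psi\le\Sigma\psi\otimes\Sigma\psi$, where
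$\Sigma\psi=\sum_{x'\in\La}\psi(\cdot+x')$. The operator $\Sigma$ commutes with $p_r$.
Starting from $\psi=1_{\{x,y\}}$ and alternating the two inequalities, we get the first
assertion with $Y=C^{1+j}$, where $j$ is the largest generation in the two trees.
This has all moments, because the expected sum of $C^{\text{generation}}$ over a tree is
finite for every $C$. We enlarge $Y$ so that it also bounds the size of the trees.

After summation over $x,y$, the individuals of two different trees contribute at most
$C\ell_r^{-d}$ to \eqref{eq:pairs}. For two individuals of the same tree, apply the first
assertion from their separation time. The tree contributes at most
$C\E[Y^3\ell_\varpi^{-2}]$, where $\varpi$ is the time since its last birth, and
$\varpi=\infty$ if there is none. Since $\P(\varpi\le s)\le Cs$, we have
$\E\ell_\varpi^{-32/15}\le C\ell^{-2}$. H\"older's inequality gives the bound
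$C\ell^{-15/8}\le C\ell_r^{-15/8}$.
\end{proof}

\subsection{Two preliminary estimates}

\begin{lem}\label{lem:mf}
If $F$ depends on the sites in $A$, then
$$
|\lan F\ran_t-\bar F(\bar u_t)|\le C\|F\|_\infty|A|^2\ell_t^{-7/4}.
$$
In particular, $u_t=\bar u_t+O(\ell_t^{-7/4})$ and
$\lan\tau_xg\ran_t=\bar g(\tau_xu_t)+O(\ell_t^{-7/4})$.
\end{lem}

\begin{proof}
The function $s\mapsto\E\bar F_{t-s}(\bar u_s)$ equals $\lan F\ran_t$ at $s=0$ and
$\bar F(\bar u_t)$ at $s=t$. By multilinearity,
$$
\bar F(u^{x,y})-\bar F(u)=(u_y-u_x)(\partial_x-\partial_y)\bar F
-(u_y-u_x)^2\partial_x\partial_y\bar F .
$$
Also $L_GF=\sum_x\tau_xg\,\partial_xF$, where $\partial_xF=F|_{\eta_x=1}-F|_{\eta_x=0}$.
Hence the derivative of that function is
$$
\E\Big[\sum_{x,i}(\nabla_i^\ell\bar u_s(x))^2\,\partial_x\partial_{x+e_i}\bar F_{t-s}(\bar u_s)
-\sum_x\Cov_{\nu_{\bar u_s}}(\tau_xg,\partial_xF_{t-s})\Big].
$$
A summand vanishes unless $x$ belongs to a close pair in $\cA_{t-s}$. By \eqref{eq:grad} and
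\eqref{eq:pairs}, the derivative is at most
$C\|F\|_\infty|A|^2\ell^2\ell_s^{-2}\ell_{t-s}^{-15/8}$ in absolute value.
Integration in $s$ gives the claim.
\end{proof}

The process $r\mapsto\lan F_r\ran_{t-r}$ is the conditional expectation of $F(\eta_t)$
given the events in $(t-r,t]$. It is thus a martingale running from $\lan F\ran_t$ to
$F(\eta_t)$. Its jumps are
$$
D_eF_r=\lan F_r\circ e\ran_{t-r}-\lan F_r\ran_{t-r}.
$$
They are bounded, and vanish unless $e$ occurs at a site or bond meeting $\cA_r$.
For the exchange $e$ on $\{x,x+e_i\}$, Lemma \ref{lem:mf} gives
\begin{equation}\label{eq:De}
\ell|D_eF_r|\le C\big(|\nabla^\ell\bar u_{t-r}(x)|+|\cA_r|^2\ell\,\ell_{t-r}^{-7/4}\big).
\end{equation}

\begin{lem}\label{lem:mom}
For a local function $F$, $p\ge2$ and $\iota>0$, there is $C$ such that, for all
$\psi:\T_N^d\to\R$,
$$
\Big\|\sum_x\psi(x)\{\tau_xF(\eta_t)-\lan\tau_xF\ran_t\}\Big\|_{L^p(\P)}
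\le C\ell^\iota\|\psi\|_2 ,\qquad \|\psi\|_2^2=\sum_x\psi(x)^2 .
$$
\end{lem}

\begin{proof}
Let $\cA_r^x$ be the dual set of $\tau_xF$. Let $Z_r$ be the maximum, over all $x$ and $y$,
of $|\cA_r^x|$ and $\#\{x':y\in\cA_r^{x'}\}$. Each of these variables is dominated by a
branching process with bounded rate; for the second, run the construction forward in time.
There are at most $\ell^C$ of them. So every moment of $Z_r$ is $O(\ell^{\iota'})$ for every
$\iota'>0$.

The martingale associated with the sum has jumps $D_e=\sum_x\psi(x)D_e(\tau_xF)_r$. The
Cauchy-Schwarz inequality, \eqref{eq:De} and \eqref{eq:grad} give
$$
|D_e|\le CZ_r\|\psi\|_2,\qquad \sum_eD_e^2\le CZ_r^6\,\ell^2\ell_{t-r}^{-2}\|\psi\|_2^2 .
$$
By Kunita's inequality, the $p$-th moment of the martingale is at most
$C\E(\int\sum_eD_e^2dr)^{p/2}+C\E\int\sum_e|D_e|^pdr$. Since
$\int_0^t\ell^2\ell_s^{-2}ds\le C\log\ell$, Minkowski's inequality completes the proof.
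\end{proof}

\section{Proof of Theorem \ref{thm:eff}}\label{sec:3}

\subsection{Correction to local equilibrium}

\begin{prop}\label{prop:corr}
Uniformly in $x_0$ and $t\in[1/4,m+2]$,
$$
\lan\tau_{x_0}g\ran_t=\bar g(\tau_{x_0}u_t)+\de\,\cC\big(u_t(x_0),\nabla^\ell u_t(x_0)\big)+o(\de).
$$
\end{prop}

\begin{proof}
Take $x_0=0$. Put $\rho=u_t(0)$, $p=\nabla^\ell u_t(0)$, $S=S_{\rho,p}$,
$r_0=(\log\ell)^{-3}$ and $s_0=\ell^2r_0$. We first show that, for a fixed finite set $A$,
\begin{equation}\label{eq:corrA}
\lan\eta_A\ran_t-\prod_{x\in A}u_t(x)=\ell^{-2}\int_0^{s_0}\E S(A_s)\,ds+o(\de).
\end{equation}

Let $A'$ be $A$ with one point $x_1$ removed, and set $F=\eta_{A'}$, $F'=\eta_{x_1}$.
Let $\tau$ be the first time at which their dual sets $\cA_r$ and $\cB_r$ intersect.
Stop at $\tau\wedge t$ the martingales associated with $F$, $F'$ and $FF'$. Before
$\tau$, no mark makes both of the first two martingales jump. Writing $\Cov_s$ for the covariance
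under the law of $\eta_s$, and using $\Cov_0=0$, we obtain
\begin{multline}\label{eq:cov}
\Cov_t(F,F')=\int_0^t\E\Big[1_{\tau>r}\Big\{\sum_{e\text{ exchange}}D_eF_r\,D_eF'_r\\
+\sum_{e\text{ collision}}\Cov_{t-r}(F_r\circ e,F'_r\circ e)\Big\}\Big]dr .
\end{multline}
A collision is a mark that makes the two sets intersect. Each nonzero term requires
a close pair with one point in each set. By Lemma \ref{lem:lines} and \eqref{eq:De},
the expectation is bounded by
\begin{equation}\label{eq:covb}
C\sum_xG_r(x)^2\big(1+|\nabla^\ell\bar u_{t-r}(x)|^2+\ell^2\ell_{t-r}^{-7/2}\big).
\end{equation}

By \eqref{eq:energy}, the range $r\ge t/2$ contributes $O(\ell^{-d})=o(\de)$. For $r\le t/2$,
the bound \eqref{eq:covb} is $O(\ell_r^{-d})$. So the range $r_0\le r\le t/2$ also contributes
$o(\de)$. For $r\le r_0$, the event that the forest has a birth before time $r$ contributes
$O(\sqrt r\,\ell_r^{-d})$, by the Cauchy-Schwarz inequality in the forest. The integral of
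this is $o(\de)$.

If there is no birth, the dual sets move by stirring. Except with probability $O(\ell^{-j})$
for every $j$, they stay within distance $\ell\sqrt{r_0}\log\ell=o(\ell)$ of the origin.
We may thus replace the torus by $\Z^d$. In this region $\bar u_{t-r}=\rho+o(1)$ and
$\nabla^\ell\bar u_{t-r}=p+o(1)$. By Lemma \ref{lem:mf}, the expression in braces is therefore
$$
S(\cA_r\cup\cB_r)-\rho S(\cA_r)+o(1)\,1_{\{\cA_r\text{ is close to }\cB_r\}} .
$$
Indeed, a bond in direction $i$ joining the two sets gives $-p_i^2\rho^{|A|-2}+o(1)$. The
collisions give, up to $o(1)$,
$$
E^{\nu_\rho}[L_G(F_rF'_r)]-E^{\nu_\rho}[L_GF_r]\,E^{\nu_\rho}[F'_r]
-E^{\nu_\rho}[F_r]\,E^{\nu_\rho}[L_GF'_r],
$$
and we use
$E^{\nu_\rho}[L_G\eta_B]=|B|f(\rho)\rho^{|B|-1}+\sum_{x\in B}\Cov_{\nu_\rho}(\tau_xg,\eta_{B\setminus\{x\}})$.
Hence
$$
\Cov_t(F,F')=\ell^{-2}\int_0^{s_0}\E[S(A_s)-\rho S(A'_s)]\,ds+o(\de),
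$$
and \eqref{eq:corrA} follows by induction on $|A|$.

For $d\ge3$, the integral in \eqref{eq:corrA} converges as $s_0\to\infty$ by \eqref{eq:lig}.
This proves the proposition in that case.

Let $d=2$. We have $S(A)=\rho^{|A|-2}\sum_{\{x,y\}\subset A}S(\{x,y\})$ unless some point of
$A$ is close to two others. By \eqref{eq:lig}, the latter has probability $O((1+s)^{-2})$ for
$A_s$, which is negligible. The difference $Z_s$ of two stirring particles is a symmetric
irreducible Markov chain on $\Z^2\setminus\{0\}$, and $\P(Z_s=x)\le C/(1+s)$ by \eqref{eq:lig}.
We claim that, for each fixed $x\neq0$ and fixed starting point,
\begin{equation}\label{eq:green}
\mathsf g(x):=\int_0^{s_0}\P(Z_s=x)\,ds=(1+o(1))\frac{\log s_0}{8\pi}.
\end{equation}

Let $\mathfrak a$ be the potential kernel of the simple random walk. It is harmonic off $0$,
with $\mathfrak a(0)=0$, $\mathfrak a(\pm e_i)=1$ and $\mathfrak a(x)=\frac2\pi\log|x|+O(1)$.
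The generator of $Z$ maps $\mathfrak a$ to $2\cdot1_{\{|x|=1\}}$. Thus
$$
2\sum_{|x|=1}\mathsf g(x)=\E\,\mathfrak a(Z_{s_0})+O(1)=\pi^{-1}\log s_0+O(1),
$$
where we used $\E|Z_{s_0}|^2\le Cs_0$ and the bound on $\P(Z_{s_0}=x)$.
Next, $\mathsf g$ differs by $O(1)$ from the resolvent kernel with parameter $1/s_0$.
The Dirichlet energy of this kernel is at most its value at the starting point, which is
$O(\log s_0)$. So $\mathsf g(x)-\mathsf g(x')=O(\sqrt{\log s_0})$ for fixed $x,x'$, and
\eqref{eq:green} follows.

Finally, $\log s_0\sim2\log\ell$ and $\sum_A\hat g(A)\binom{|A|}2\rho^{|A|-2}=f''(\rho)/2$.
Since $\partial_0\bar g=-\bar c^+-\bar c^-$, we also have
$$
\sum_{x\ne0}S(\{0,x\})=2\rho(1-\rho)(f'+\bar c^++\bar c^-)-2|p|^2 .
$$
Together these give the first line of \eqref{eq:C}.
\end{proof}

\subsection{The equation between grid times}

We prove part (1). The mean satisfies $\partial_tu(x)=\De^\ell u(x)+\lan\tau_xg\ran_t$.
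Let $\tilde u$ solve the same equation as $\bar u$, starting from $u_{1/4}$ at time $1/4$.
By Proposition \ref{prop:corr} and Duhamel's formula, $u'=u-\tilde u$ satisfies
$|u'|+|\nabla^\ell u'|\le C\de$. For $t\ge1$, the difference quotients of $\tilde u$ of each
order are bounded. So, for each $j$, $\tilde u$ is the restriction to $\ell^{-1}\Z^d$ of a
function with bounded $C^j$ norm. In particular $\partial_tu$ is bounded for $t\ge1$.

By Poisson summation, $I$ reproduces polynomials. It therefore reproduces restrictions of
functions bounded in $C^j$, together with five derivatives, up to $O(\ell^{-3})$ when $j$ is
large. The first five derivatives of $Iu'$ are $O(\de\ell^{1/2})$. Also,
$I(\phi u')=\phi Iu'+O(\de\ell^{-1/10})$ for bounded Lipschitz $\phi$. Linearizing $\bar g$
at $\tilde u$, we get
$$
I\big(\bar g(\tau_\cdot u)\big)(y)=\bar g\big(Iu(y+\cdot/\ell)\big)+o(\de),\qquad
I\big(\cC(u,\nabla^\ell u)\big)=\cC(Iu,\nabla Iu)+o(1).
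$$
Moreover $I$ commutes with lattice shifts. Taylor's formula, applied to $\De^\ell Iu$ and to
$\bar g(Iu(y+\cdot/\ell))$ with remainders $O(\ell^{-3})$, gives \eqref{eq:eff} with $b$ in
place of $\b$. Passing to the moving frame replaces $b$ by $\b$.

\subsection{Estimates on the jumps}

For $s\le t$, let $\xi_{s,t}=\E[\eta_t|\cF_s]-u_t$. Duhamel's formula gives
$$
\xi_{s,t}=p_{t-s}*(\eta_s-u_s)
+\int_s^tp_{t-r}*\E\big[\tau_\cdot g(\eta_r)-\lan\tau_\cdot g\ran_r\,\big|\,\cF_s\big]dr .
$$
We have $\|p_r\|_2\le C\ell_r^{-1}$ and $\|\nabla^\ell p_r\|_2\le C\ell\,\ell_r^{-2}$.
So Lemma \ref{lem:mom} yields, for all $p\ge2$ and $\iota>0$,
\begin{equation}\label{eq:xi}
\|\xi_{s,t}(x)\|_{L^p}\le C\ell^\iota\ell_{t-s}^{-1},\qquad
\|\xi_{s,t}(x+e_i)-\xi_{s,t}(x)\|_{L^p}\le C\ell^\iota\ell_{t-s}^{-2}.
\end{equation}
Part (4) follows from the first bound, a union bound over sites and grid times, and the
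Lipschitz continuity of the predictions in $t$.

After a shift of time, the jump of $v$ is a translate of $I\xi_{h,t}$ with $t=m+h$. It has
mean zero. Fix $x_0$, and let $\psi_r\ge0$ solve
$$
-\partial_r\psi=\De^\ell\psi+f'(u_r)\psi,\qquad \psi_t=1_{\{x_0\}}.
$$
Let $M_r(x)$ be the Dynkin martingale of $\eta_r(x)$, and put
$$
\mathcal N_r(x)=\tau_xg(\eta_r)-\lan\tau_xg\ran_r-f'(u_r(x))(\eta_r(x)-u_r(x)).
$$
Then
\begin{equation}\label{eq:lin}
\xi_{h,t}(x_0)=\int_0^h\sum_x\psi_r(x)\,dM_r(x)
+\int_0^t\sum_x\psi_r(x)\E[\mathcal N_r(x)|\cF_h]\,dr .
\end{equation}

We show that the last integral is $O(\ell^{-7/4})$ in every $L^p$. For $r\le2h$ we have
$\|\psi_r\|_2\le C/\ell$, so this range contributes $O(h\ell^{\iota-1})$ by Lemma \ref{lem:mom}.
For $r\ge2h$, apply Lemma \ref{lem:mf} from time $0$ and from time $h$:
$$
\E[\mathcal N_r(x)|\cF_h]=\bar g(\tau_x(u_r+\xi_{h,r}))-\bar g(\tau_xu_r)
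-f'(u_r(x))\xi_{h,r}(x)+O(\ell_r^{-7/4}).
$$
The first three terms together are bounded by finitely many terms near $x$ of the forms
$\xi^2$, $\ell^{-1}|\nabla^\ell u||\xi|$ and $\ell^{-1}|\nabla^\ell\xi|$.
By \eqref{eq:grad} and \eqref{eq:xi}, these are $O(\ell^{2\iota}\ell_r^{-2})$ in $L^p$.
Since $\|\psi_r\|_1\le C$, integration in $r$ proves the assertion.

For $r\le h$, the function $\psi_r$ is obtained from $\psi_1$ by a heat evolution of duration
$1-r$ with a bounded potential. By Duhamel's formula, $\psi_r$ and $\nabla^\ell\psi_r$
are $O(\|\psi_1\|_1)$ in the $\ell^1$ norm and $O(\ell^{-d}\|\psi_1\|_1)$ in the
maximum norm. So the martingale in \eqref{eq:lin} has jumps $O(\ell^{-d})$, and its
predictable bracket is at most $C'h\ell^{-d}\|\psi_1\|_1^2$, with $C'$ independent of $m$.
It follows that $\|\xi_{h,t}(x_0)\|_{L^p}\le C\ell^{-13/8}$ and
\begin{equation}\label{eq:var}
\E\,\xi_{h,t}(x_0)^2\le h\big(2C'\ell^{-d}\|\psi_1\|_1^2+C\ell^{-9/4}\big).
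\end{equation}
The weights defining $I$ are absolutely summable, uniformly in $N$. This proves (2), and
also (3) for $d\ge3$.

For (3) with $d=2$, the Feynman-Kac formula gives
$\|\psi_1\|_1=\E\exp\int_1^tf'(u_r(X_{t-r}))dr$, where $X$ is the random walk with generator
$\De^\ell$ started from $x_0$. Consider any sequence along which $N\to\infty$, $\e_1\to0$,
$u\in[\a_1-\e_1,\a_2+\e_1]$ on $[1,t]$, and $|u_t(x_0)-\a_i|\le3\e_1$. Every local limit
of $u$, centered at $x_0$, solves $\partial_tu=\De u+f(u)$ on $[1,m]\times\R^2$. It has
values in $[\a_1,\a_2]$ and equals $\a_i$ at $(m,0)$. By the strong maximum principle it is
identically $\a_i$. Hence $\|\psi_1\|_1\to e^{(m-1)f'(\a_i)}$, which is as small as we wish for
large $m$. The weights of $I$ at distance more than $\ell^{-1/20}$ from $y$ have total mass
$O(\ell^{-p})$ for every $p$. So \eqref{eq:var} gives (3). \qed

\section{Interface motion from the effective equation}\label{sec:4}

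Let $\mu=1/R$ if $\theta<\infty$, and $\mu=\de$ if $\theta=\infty$. Then
\begin{equation}\label{eq:mu}
R^{-1}=(a_1+o(1))\mu,\quad \de=(a_2+o(1))\mu,\quad \ell^{-1}\le C\sqrt\mu,\quad
R^{-1}\le\mu\le R^{-c}
\end{equation}
for large $N$. A macroscopic point $(t,x)$ corresponds to the argument $(Rt/\mu,Rx)$ of $v$.
We write whp for ``with probability tending to $1$'', and put $\tau_N=\lceil(\log R)^2\rceil$.

Call a macroscopic point of $[0,\infty)\times\T^d$ \emph{sparse} if it has a relative
neighborhood on which, whp, $v$ is bounded by a constant $\rho<\a_*$. In this definition
only values of $v$ at times at least $2\tau_N$ are considered. By Theorem \ref{thm:eff}(4),
the notion does not depend on $m$.

\begin{theorem}\label{thm:sparse}
Every point at which $w<0$ is sparse.
\end{theorem}

\subsection{Estimates away from the interface}

\begin{lem}\label{lem:bulk}
Let $\ga,m,\e_1$ be as in Theorem \ref{thm:eff}{\rm(3)}, and fix $T$ and $\rho<\a_*$.
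Whp the following hold for all times up to $TK$.

{\rm(1)} We have $\a_1-o(1)\le v\le\a_2+o(1)$ for $t\ge\tau_N/4$, and $H_t$ occurs for $t\ge\tau_N/2$.

{\rm(2)} If $s\ge m$ and $v(s,\cdot)\le\rho$ on the cube of center $y$ and radius $\sqrt R$,
then $v(s+\tau_N,y)\le\a_1+C_1\sqrt{\ga\mu}$. The constant $C_1$ does not depend on $\ga,m,\e_1$.

{\rm(3)} For each compact $Q\subset\{w_0<0\}$, $v(m,\cdot)$ is bounded on $RQ$ by a constant less than $\a_*$.
\end{lem}

\begin{proof}
Let $X$ solve $\partial_tX=\De X-X$ between grid times, start from $0$, and have the same
jumps as $v$. Whp all the jumps are at most $\ell^{-3/2}$, so $|X|\le C\ell^{-3/2}/h=o(1)$.
Then $v-X$ is continuous in time and solves the Allen-Cahn equation with a forcing $o(1)$.
Comparison with spatially constant solutions gives the bounds in (1). The assertion on $H_t$
follows from them and Theorem \ref{thm:eff}(4).

For (2), we may assume $\rho>\a_1$. On the cube, compare $v-X$ with $\zeta(t)+B$, where
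$\zeta'=f(\zeta)+o(1)$, $\zeta(s)=\rho+o(1)$, and
$$
B(t,y')=2e^{C(t-s)-\sqrt R}\sum_i\cosh(y_i'-y_i).
$$
With (1), this shows that $v=\a_1+o(1)$ for $t\in[s+\tau_N/2,s+\tau_N]$ on the cube of radius
$\sqrt R/2$. By interpolation, $\nabla v=o(1)$ at these times on the cube of radius $\sqrt R/3$.

Define $X'$ like $X$, but keep a jump at $(t,y')$ only if $H_t$ occurs and
$|v(t-,y')-\a_1|\le\e_1$. Each value of $X'$ is a sum of martingale differences. By Theorem
\ref{thm:eff}(3), their conditional variances add up to at most $C\ga\de/\log\ell$. Apart from
an event of probability $O(\ell^{-p})$, they are bounded by $\ell^{-3/2}$. Freedman's
inequality \cite{Fr}, applied after truncation from above, bounds the probability that such a
sum exceeds $x$ by
$$
\exp\{-cx^2/(\ga\de/\log\ell+\ell^{-3/2}x)\}+O(\ell^{-p}).
$$
The supremum of $|X'|$ is attained at grid times. There $X'$ is the last jump plus a function
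with Lipschitz constant at most $\ell^C$. A union bound over a net of polynomial size thus
gives $\|X'\|_\infty\le C\sqrt{\ga\mu}$ whp, with $C$ independent of $\ga,m,\e_1$.

In the last region considered, $Z=v-\a_1-X'$ has no jumps. Where $Z\ge0$, \eqref{eq:eff} and
\eqref{eq:mu} give
$$
\partial_tZ-\De Z\le-cZ+C\|X'\|_\infty+o(\sqrt\mu).
$$
The maximum principle, with a barrier of the form $B$, proves (2), because
$e^{-c\tau_N}=o(\sqrt\mu)$.

For (3), apply (B2) on a compact neighborhood of $Q$. On a smaller neighborhood, whp
$$
\bar u_t\le p_t*\eta_0+Ct\le\rho+Cr/\sqrt t+Ct+o(1).
$$
Choose $t$ and then $r$ so that the right side is less than $\a_*$. On $[t,m]$ we have
$\partial_t\bar u=\De^\ell\bar u+f(\bar u)+o(1)$. The comparison used above, now on the
lattice, keeps $\bar u$ below a constant less than $\a_*$. Lemma \ref{lem:mf} and Theorem
\ref{thm:eff}(1) transfer this bound to $v(m,\cdot)$.
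\end{proof}

The main step is the next proposition. In it, $O\subset\T^d$ is open, $0\le t_0<t_1$, and
$D$ is continuous on $[t_0,t_1]\times\bar O$. We assume that, for some $r_0>0$ and
$\nu\in(0,1)$, the function $D$ is smooth near $\{|D|\le r_0\}$ and satisfies there
\begin{equation}\label{eq:strict}
|\nabla D|=1,\qquad \partial_tD\ge a_1\De D+a_2\cV(\nabla D)+4\nu .
\end{equation}

\begin{prop}\label{prop:barrier}
{\rm(1)} Let $t_0>0$. If every point of $\{D\le r_0\}$ on the parabolic boundary of
$(t_0,t_1)\times O$ is sparse, then so is every point of $\{D<0\}$ in $(t_0,t_1)\times O$.

{\rm(2)} Let $t_0=0$ and $O=\T^d$. If $w_0<0$ on $\{D(0,\cdot)\le r_0\}$, then every point of
$\{D<0\}$ with $t<t_1$ is sparse.
\end{prop}

\subsection{A modified wave profile}

Let $U$ be the standing wave, so that $U'=P_0(U)$. Let $\cR_n(\rho)$ be the value of
$\cR[U(n\cdot y)]$ at a point where $U=\rho$. It is a polynomial in $(\rho,n)$.
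Since $U''=-f(U)$ and $\int U''''U'=0$, the definition \eqref{eq:V} reads
\begin{equation}\label{eq:solv}
\sigma\cV(n)=\int_{\a_1}^{\a_2}\{\cR_n+1_{d\ge3}\b_nP_1\}\,d\rho,\qquad \b_n=\b\cdot n .
\end{equation}

We construct a positive function $P(\rho,n)$ that plays the role of the slope of a strict
supersolution at the level $\rho$. Primes denote derivatives in $\rho$. Fix $c_1>0$ such that
$W(\a_1+4c_1\e)\le\e^2/2$ for small $\e$, and let $M=(2d+20)/c_1$. For $\nu_1>0$, put
$$
\e=\sqrt{\nu_1\mu},\quad \pi_0=\frac\e{M\log R},\quad \rho_j=\a_1+jc_1\e,\quad
c_N(n)=\de\cV(n)+\nu\mu .
$$
The \emph{tail} is the set of $\rho$ within $\e_1$ of $\a_1$ or $\a_2$. The \emph{core} is the rest
of $[\a_1,\a_2]$. Let $\varsigma(\rho)=\ga\de/\log\ell$ in the tail, and
$\varsigma(\rho)=C_m\de/\log\ell$ elsewhere, where we take $C_m\ge\ga$.
By Theorem \ref{thm:eff}(1), there is $C_2$, depending on $m$, such that
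$\de|\cR[v]-\cR_n(v)|\le C_2\mu$ for $|n|\le1$.

\begin{lem}\label{lem:profile}
There is $C_0$, depending only on $f$, such that the following holds with $\la=8C_0+8$.
One can choose $\nu_1$, then $\ga$ with $C_1\sqrt{\ga\mu}\le c_1\e$, and then $m$ and $\e_1$ as in
Theorem \ref{thm:eff}{\rm(3)}, so that for large $N$ there is a $C^1$ function $P\ge\pi_0$ on
$[0,\a_2+\e_1]\times\{|n|\le1\}$ with these properties.

{\rm(1)} $P=\pi_0$ for $\rho\le\rho_4$, and $P\to P_0$ uniformly on $[\a_1,\a_2]$. Moreover,
$$
|P'|\le C_0,\qquad \int_{\a_1}^{\a_2+\e_1}\frac{d\rho}P\le C\log R,\qquad
|\partial_nP|\le C(\log R)^2P .
$$

{\rm(2)} $2\la\varsigma/\pi_0\le|f|/4$ on $[\rho_1,\a_1+\e_1]$.

{\rm(3)} For $\rho\ge\rho_1$,
\begin{equation}\label{eq:ode}
f+PP'+\frac{\b_nP}\ell+\de\cR_n-c_NP+\frac{2\la\varsigma}P
\le-\frac{\nu_1\mu}2-C_2\mu1_{\rm tail}.
\end{equation}
\end{lem}

\begin{proof}
Let $\chi_1$ be continuous with values in $[0,1]$, equal to $1$ on the tail and to $0$ at
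distance more than $2\e_1$ from $\{\a_1,\a_2\}$. For $\rho\ge\a_1$, set
\begin{gather*}
\mathcal E=\nu_1\mu+C_3\mu\chi_1+\frac{C_4\ga\de}{\log\ell}(W+\e^2)^{-1/2},\\
Q=W+\frac{P_0P_1}\ell+Q_2,\qquad
Q_2=\int_{\a_1}^\rho\Big\{c_NP_0-\frac{\b_nP_1}{\ell^2}-\de\cR_n-\mathcal E\Big\}.
\end{gather*}
The constant $C_4$ will depend only on $f$, and $C_3$ may depend on $m$ but not on $\e_1$.
Let $\vartheta(x)$ equal $0$ for $x\le1$, $(x-1)^2/4$ for $1\le x\le3$, and $x-2$ for $x\ge3$.
Thus $\vartheta'=\min(\sqrt\vartheta,1)$. Define
$$
P^2=\pi_0^2+2\e^2\vartheta(Q/\e^2)\quad(\rho\ge\a_1),\qquad P=\pi_0\quad(\rho\le\a_1).
$$

Take $\nu_1=\nu\sigma/16$. Since $\log(1/\e)\le C\log\ell$, we have
$\int\mathcal E\le(\nu_1+CC_3\e_1+C\ga)\mu$. This is at most $\nu\sigma\mu/4$ if $\ga$ and then
$\e_1$ are small. By \eqref{eq:solv}, $Q_2(\a_2)\ge(3/4-o(1))\nu\sigma\mu$. Hence
$Q_2\ge8\e^2$ on a fixed neighborhood of $\a_2$, which we may assume to contain
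$[\a_2,\a_2+\e_1]$. Also $|Q_2|\le C\mu$, and the integrand of $Q_2$ is $o(\e)$. Therefore
\begin{equation}\label{eq:Q}
\begin{gathered}
Q=W+o(W+\e^2)\ \text{ on }[\a_1,\a_*],\qquad
Q\ge W/2+4\e^2\ \text{ on }[\a_*,\a_2+\e_1],\\
Q'=-f+o(\sqrt W+\e).
\end{gathered}
\end{equation}
In particular $P=\pi_0$ up to $\rho_4$.

We have $PP'=\vartheta'Q'$. Where $Q\le3\e^2$, we have $P\ge\e\vartheta'$ and $|Q'|\le C\e$.
Where $Q\ge3\e^2$, we have $P^2\ge2Q/3$ and $|Q'|\le C\sqrt Q$. So $|P'|\le C_0$, with $C_0$
depending only on $f$. The set $\{Q\le3\e^2\}$ has length $O(\e)$, and outside it
$P\ge c\sqrt{W+\e^2}$. This gives the bound on $\int d\rho/P$. Together with
$|\partial_nQ|\le C(W/\ell+\mu)$, it also gives the bound on $\partial_nP$. Finally,
$P^2=(P_0+P_1/\ell)^2+O(\mu)$. Thus $P-P_0-P_1/\ell$ is $O(\sqrt\mu)$ everywhere on
$[\a_1,\a_2+\e_1]$, with a constant independent of $\e_1$, and $O(\mu)$ in the core. This proves (1).

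In the tail, $\varsigma/\pi_0\le CM\ga\e/\nu_1$, while $|f|\ge c\e$ on $[\rho_1,\a_1+\e_1]$.
So (2) holds if $\ga$ is small enough.

By the definition of $Q$, the first five terms of \eqref{eq:ode} add up to
$$
-(1-\vartheta')Q'-\mathcal E+\frac{\b_n}\ell\Big(P-P_0-\frac{P_1}\ell\Big)-c_N(P-P_0).
$$
The last two terms are $o(\mu)$ in the core and $O(\mu)$ in the tail. We choose $C_3$ to exceed
$C_2$ by the constant in the latter bound. The first term is nonpositive for $\rho\ge\rho_1$,
by \eqref{eq:Q}.

It remains to absorb $2\la\varsigma/P$. In the core this term is $o(\mu)$. In the part of the tail where
$P\ge\e/2$, we have $P\ge c\sqrt{W+\e^2}$, and the last term of $\mathcal E$ absorbs it with
$C_4=2\la/c$. Where $P<\e/2$, we have $\rho-\a_1=O(\e)$, $\vartheta'\le1/2$ and $Q'\ge|f|/2$.
There it is absorbed by $(1-\vartheta')Q'$, because of (2).
\end{proof}

\subsection{Proof of Proposition \ref{prop:barrier}}

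\emph{Step 1: the functional.}
Define
$$
k(\rho,n)=\frac P{\pi_0}\exp\int_{\rho_2}^\rho\frac{\la+\b_n/\ell}P,\qquad
\Psi(\rho,n)=\int_0^\rho k .
$$
Then
\begin{equation}\label{eq:k}
k'P-kP'=(\la+\b_n/\ell)k .
\end{equation}
Both $k'P/k$ and $(kP)'/k$ lie in $[\la/2,2\la]$. By Lemma \ref{lem:profile}(1), on
$[\a_1/2,\a_2+\e_1]$ we have
\begin{equation}\label{eq:Psi}
\begin{gathered}
\Psi\asymp kP\asymp k^2/k',\qquad k\le R^C,\qquad
|\partial_nk|/k+|\partial_n\Psi|/\Psi\le C(\log R)^3,\\
k\le R^{-2d-20}\ \text{ for }\rho\le\rho_1,\qquad
k\ge R^{d+10}\ \text{ for }\rho\ge\rho_{5/2}.
\end{gathered}
\end{equation}
Extend $\Psi$ by constants outside this interval.

Let $z(t,y)=RD(\mu t/R,y/R)$. Let $n(t,y)$ be a macroscopically smooth field with $|n|\le1$
that equals $\nabla z$ on $\{|D|\le3r_0/4\}$. On this set, by \eqref{eq:strict} and \eqref{eq:mu},
\begin{equation}\label{eq:z}
(n\cdot\nabla)n=0,\qquad \partial_tz\ge V+2\nu\mu,\qquad\text{where } V=\De z+c_N(n).
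\end{equation}
Also $|\nabla n|\le C/R$, $|V|\le C\mu$, and $|\partial_tn|+|\nabla V|\le C\mu/R$.

In case (1), start at the first grid time $t_*$ after $Rt_0/\mu$. In case (2), start at
$t_*=m+\tau_N$. By compactness and Lemma \ref{lem:bulk}, there is $r_1>0$ such that, whp,
\begin{equation}\label{eq:bdry}
\begin{gathered}
v\le\rho_1\text{ on }\{D\le3r_0/4\}\text{ at time }t_*,\\
\text{and at all later times within macroscopic distance }2r_1\text{ of }\partial O.
\end{gathered}
\end{equation}
Let $\chi$ be a macroscopic cutoff supported in $\{D\le3r_0/4\}\cap O$, equal to $1$ where
$D\le r_0/2$ and the distance to $\partial O$ is at least $r_1$. Let $\Xi$ be smooth and
nondecreasing, constant on $(-\infty,0]$, with $\Xi(s)=s$ for $s\ge1$. Set
$$
\om=\chi e^{-\la\Xi(z)},\qquad \Phi(t)=\int\om\,\Psi(v,n)\,dy .
$$

We work on an interval $[t',t'+h)$ of the grid on which the bounds of Lemma \ref{lem:bulk}(1)
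and \eqref{eq:bdry} hold, and for which $H_{t'+h}$ occurs and $\Phi(t')\le1$. These conditions
are $\cG_{t'}$-measurable. During the interval $v$ changes by $O(h)$, and
$h\ll\pi_0$ since $\pi_0\ge c/(\ell\log\ell)$. So $\om\Psi$ and $\om k/P$ change by factors
$1+o(1)$, apart from negligible errors due to $\chi$, and $\Phi\le2$. We claim that
\begin{equation}\label{eq:thr}
v\le\rho_3\quad\text{on }\{z\le2\}\cap O .
\end{equation}
Near $\partial O$ this is \eqref{eq:bdry}. If it failed elsewhere, then $v\ge\rho_{5/2}$ and $\om\ge c$
on a ball of radius $c\e$. By \eqref{eq:Psi}, this would give $\Phi\ge c\e^d\pi_0R^{d+10}>2$.

\smallskip
\emph{Step 2: the drift.}
Put $\mathcal I=2\la\varsigma(v)\om k/P$. We show that
\begin{equation}\label{eq:drift}
\frac{d\Phi}{dt}+\int\mathcal I\,dy\le CR^{-5}.
\end{equation}
At points where $v\le\rho_1$ or $\chi\ne1$, all the terms below are $O(R^{-d-5})$. This follows
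from \eqref{eq:Psi}, \eqref{eq:bdry} and the smallness of $e^{-\la r_0R/2}$. So assume $v>\rho_1$
and $\chi=1$.

First let $z\ge2$, so that $\om=e^{-\la z}$. Put $q=\nabla v-Pn$. Write $\nabla^*$ for the part
of the spatial gradient that acts through $n$. By \eqref{eq:z}, $n\cdot\nabla^*=0$.
Expanding the divergences and using \eqref{eq:k}, we find
\begin{align*}
\om k\Big(\De v+\frac{\b_n}\ell\,n\cdot\nabla v\Big)
&=\dv(\om kq)+\om\Big\{-k'|q|^2-q\cdot\nabla^*k\\
&\hspace{32mm}+kP\Big(P'+\frac{\b_n}\ell+\De z\Big)\Big\},\\
\om VkP&=\dv(\om V\Psi n)+\om\{\la V\Psi-Vk\,n\cdot q-\Psi\dv(Vn)\}.
\end{align*}
For the tangential drift, let $\b^\perp=\b-\b_nn$ and $J^\perp=\int_0^vk\b^\perp d\rho$.
Since $J^\perp\cdot\nabla\om=0$,
$$
\ell^{-1}\om k\,\b^\perp\cdot\nabla v=\ell^{-1}\dv(\om J^\perp)
+O\big((\log R)^3/(\ell R)\big)\om\Psi .
$$
The error here is $o(\mu)\om\Psi$, and so is the term of $\partial_t(\om\Psi)$ that comes from
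$\partial_tn$. By \eqref{eq:Psi} and \eqref{eq:mu},
$$
|q\cdot\nabla^*k|+|Vk\,n\cdot q|\le\tfrac12k'|q|^2+o(\mu)\Psi .
$$
The weight contributes $-\la\partial_tz\,\om\Psi$. By \eqref{eq:z}, this absorbs
$\la V\om\Psi$ and all the terms $o(\mu)\om\Psi$. Set $J=-kPn+V\Psi n+J^\perp/\ell$.
From \eqref{eq:eff} and \eqref{eq:ode} we obtain
\begin{multline}\label{eq:pt}
\partial_t(\om\Psi)+\mathcal I\le\dv(\om k\nabla v+\om J)-\tfrac12\om k'|q|^2\\
+\om k\big\{\de(\cR[v]-\cR_n(v))-\nu_1\mu/4\big\}1_{\{v\in\rm core\}} .
\end{multline}

Next let $z\le2$. Take a smooth $\chi_2(z)$ equal to $0$ for $z\le1$ and to $1$ for $z\ge2$.
Here $P=\pi_0$ and $f(v)\le-c\e$, by \eqref{eq:thr}. The divergence of $\om\chi_2J$ is
$O(\om\Psi+\om k|\nabla v|)$. Hence, by \eqref{eq:Psi} and Lemma \ref{lem:profile}(2),
\begin{align*}
&\partial_t(\om\Psi)+\mathcal I-\dv(\om k\nabla v+\om\chi_2J)\\
&\quad\le\om\big\{-k'|\nabla v|^2+Ck|\nabla v|+C\Psi+k(f+C\de+2\la\varsigma/\pi_0)\big\}\\
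&\quad\le\om k\{3f/4+C\de+C\pi_0\}\le0 .
\end{align*}

The divergences integrate to zero, so it remains to treat the last term of \eqref{eq:pt}. Call $y$ \emph{bad} if
this term is positive at $y$. Then $v(y)$ is in the core and $\cR[v]-\cR_n(v)\ge c$ at $y$,
since $\de\le C\mu$. Choose a fixed small $r_2$ such that $v$ stays at distance at least
$\e_1/2$ from $\a_1$ and $\a_2$ on the ball $B(y,r_2)$. By \eqref{eq:thr}, this ball lies in $\{z>2\}$.

We claim that $\int_{B(y,r_2)}|q|^2\ge c'>0$ for every bad $y$ and large $N$. Otherwise the
$C^5$ bound gives a limit of translates of $v$ in $C^4$ that satisfies $\nabla v=P_0(v)n$ on the
ball, with $n$ a constant unit vector. This limit is a translate of $U(n\cdot y)$. So it has
$\cR[v]=\cR_n(v)$, which is a contradiction.

On such balls, $\om k$ and $\om k'$ are comparable to the value of $\om k$ at the center, apart
from the negligible region $D\ge r_0/3$. By Fubini's theorem, the bad points therefore contribute at
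most $C\de$ times the integral of $\om k'|q|^2$ over $\{z>2,\ v>\rho_1\}$. This is absorbed by the
second term of \eqref{eq:pt}, and \eqref{eq:drift} follows.

\smallskip
\emph{Step 3: the jumps.}
If $\|\xi\|_\infty\le\ell^{-3/2}$, then $|\xi|\ll\pi_0$, and Taylor's formula gives
$$
\Psi(v+\xi)\le\Psi(v)+k\xi+(\la+o(1))(k/P)\xi^2 .
$$
Larger jumps contribute $O(\ell^{-p})$ to the conditional expectation, for every $p$. By Theorem
\ref{thm:eff}(2) and (3), the expected jump of $\Phi$ at $t'+h$ is thus at most
$\int_{t'}^{t'+h}\int\mathcal I\,dy\,dt+ChR^{-5}$. With \eqref{eq:drift}, we get
$$
\E[\Phi(t'+h)|\cG_{t'}]\le\Phi(t')+ChR^{-5}.
$$

Stop at the first grid time at which one of the conditions of Step 1 fails. On the event
\eqref{eq:bdry} we have $\Phi(t_*)=o(1)$, and the time interval has length $O(R^2)$. So the
stopped value of $\Phi$ has expectation $o(1)$ on the event that the initial bound holds.
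By Markov's inequality, whp it is less than $1$. The other conditions hold whp throughout.
Hence whp there is no stopping before time $Rt_1/\mu$, and \eqref{eq:thr} holds at all times
from $t_*$ on. This proves the proposition. \qed

\subsection{Proof of Theorems \ref{thm:sparse} and \ref{thm:main}}

Let $\mathcal Z$ be the closed set of points that are not sparse. We will use the shrinking balls
\begin{equation}\label{eq:ball}
D(t,x)=|x-\bar x|-\sqrt{r^2-2d(t-t_0)},\qquad t_0\le t\le t_0+r^2/(3d).
\end{equation}
For small $r$ they satisfy \eqref{eq:strict} near $\{D=0\}$. Proposition \ref{prop:barrier}(2),
applied to these balls, shows that $w_0\ge0$ on $\mathcal Z\cap\{t=0\}$.

We show that $1_{\mathcal Z}$ is a viscosity subsolution of \eqref{eq:LS}. Let $\phi$ be smooth,
and let $1_{\mathcal Z}-\phi$ have a local maximum at $(\bar t,\bar x)$ with $\bar t>0$. If this
point is not in $\mathcal Z$, then $\phi$ has a local minimum there and the required inequality is
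immediate. Otherwise we may assume that $\phi(\bar t,\bar x)=0$, and that $\phi>0$ at all other
nearby points of $\mathcal Z$. By the standard reduction (\cite{BG}, \cite[Section 2.2]{Gi}), it
suffices to verify the inequality when $\nabla\phi\ne0$, and to show $\partial_t\phi\le0$ when
$\nabla\phi=0$ and $\nabla^2\phi=0$.

Suppose that $\nabla\phi\ne0$ and the inequality fails. Let $D_0$ be the signed distance to
$\{\phi(t,\cdot)=0\}$, with the sign of $\phi$. It satisfies \eqref{eq:strict}, for some $\nu$,
on a small closed cylinder centered at $(\bar t,\bar x)$. On the intersection of $\mathcal Z$ with
the parabolic boundary, $D_0\ge3r_0$ for some $r_0>0$. Proposition \ref{prop:barrier}(1) with
$D=D_0-r_0$ shows that $(\bar t,\bar x)$ is sparse, which is a contradiction.

Suppose next that $\nabla\phi=0$, $\nabla^2\phi=0$ and $\partial_t\phi>0$. For small $r$, we have
$\phi<0$ on the ball $B(\bar x,2r)$ at time $t_0=\bar t-r^2/(4d)$. So these points are sparse.
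Proposition \ref{prop:barrier}(1), with $O=\T^d$ and \eqref{eq:ball}, gives the same contradiction.

The equation \eqref{eq:LS} is geometric and satisfies the comparison principle between
semicontinuous sub- and supersolutions \cite{Gi}. For each $\e>0$, the function
$\min\{1,(1+w/\e)_+\}$ is a solution that dominates $1_{\mathcal Z}$ at time $0$. It therefore
does so at all times. Letting $\e\downarrow0$ gives $\mathcal Z\subset\{w\ge0\}$, which is Theorem
\ref{thm:sparse}.

By Lemma \ref{lem:bulk}, whp $v=\a_1+o(1)$ on any compact subset of $\{w<0,\,t>0\}$.
The function $1-v$ satisfies an equation of the form \eqref{eq:eff} with reaction term
$-f(1-\cdot)$, together with the other assertions of Theorem \ref{thm:eff}. For it, the
formula \eqref{eq:solv} gives the forcing $-\cV(-n)$, and $-w$ solves the corresponding level
set equation. The same argument thus gives $v=\a_2+o(1)$ on compact subsets of $\{w>0,\,t>0\}$.

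Finally, apply Lemma \ref{lem:mom} conditionally on $\cG_{Kt_N}$. It shows that
$\lan\tilde\a^N(t_N),\fa\ran$ differs from its conditional mean by $O(\ell^\iota N^{-d/2})$ in $L^2$.
By Theorem \ref{thm:eff}(1), the conditional mean is $\int v(Rt/\mu,Rx)\fa(x)\,dx+o(1)$.
Since $v$ is bounded, Theorem \ref{thm:main} follows. \qed

\subsection{Proof of Corollary \ref{cor:sharp} and computation of Example \ref{exa}}

Condition \eqref{eq:range} is equivalent to $\theta_N\to0$. The level set flow agrees with the
smooth flow while the latter exists. So the sufficiency in (1) follows from Theorem \ref{thm:main}.

For the necessity, pass to a subsequence with $\theta>0$. Choose $\mathbf j\in\Z^d\setminus\{0\}$
with $\cV(\mathbf j/|\mathbf j|)\ne0$, and let $\Ga_0=\{\cos(2\pi\mathbf j\cdot x)=0\}$. This
hypersurface is stationary under mean curvature flow. Since $\cV$ is even, under \eqref{eq:LS} the
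same phase advances at constant speed across every component of $\Ga_0$. After a finite time,
$w$ has one sign on all of $\T^d$. For $\theta<\infty$, this contradicts the mean curvature limit.
For $\theta=\infty$, one phase fills the torus by a time $O(1/\theta_N)$. Iterating Lemma
\ref{lem:bulk}(2), or its analogue for $1-v$, shows that this persists up to any fixed macroscopic
time. Again the mean curvature limit fails.

In (2), sufficiency is clear. Conversely, start from a small sphere and use (1). Convergence of
$\a^N(t)$ to the same limit as $\tilde\a^N(t)$ forces $t\bar bK/N\to0$ modulo $\Z^d$ for every small
$t$. Integrating $\exp(2\pi it\bar b_jK/N)$ over $t$ then gives $\bar bK/N\to0$. \qed

\medskip
In Example \ref{exa}, put $y=\rho-1/2\in[-1/4,1/4]$. Then
\begin{gather*}
f=2y-32y^3,\qquad P_0=4(\tfrac1{16}-y^2),\qquad \sigma=\tfrac1{12},\qquad
\sigma^{-1}\!\int y^2P_0=\tfrac1{80},\\
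b=(16+16y-32y^2)n_1+(8-32y^2)n_2 .
\end{gather*}
This gives the value of $\bar b$. For $d=2$, the odd part of $f'+\bar c^++\bar c^-$ is $16y$, so
$$
\cV=\frac{12}{4\pi}\int_{-1/4}^{1/4}(-192y)\big(\tfrac14-y^2\big)16y\,dy=-\frac{102}{5\pi}.
$$
For $d\ge3$, $n_1=je_1$, $n_2=e_2$ and $n=e_1$, we have
$$
\b_n=j\{16y-32(y^2-\tfrac1{80})\},\qquad P_1=j(\tfrac1{16}-y^2)(4-\tfrac{32}5y).
$$
The three terms in braces in \eqref{eq:V} integrate to $-2j^2/75$, $-j^2/15$ and $0$.
The function $S_{\rho,p}(A)$ vanishes unless two points of $A$ differ by one of a bounded
number of vectors. So $\cC$ is bounded uniformly in $j$, by \eqref{eq:lig}. Hence
$\cV(e_1)=-\frac{28}{25}j^2+O(1)$.

\end{document}
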